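\documentclass[12pt]{amsart}

\usepackage{amssymb}

\advance\textheight1cm
\advance\headheight1.15pt

\let\phi=\varphi
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\FF{{\mathbb F}}
\def\Ncy{N^{\mathrm{cy}}}
\def\Nsn{N^{\mathrm{sn}}}
\def\tK{\widetilde K}
\def\tE{\widetilde E}
\def\q{/\!\!/}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title[$K$-theory of noncommutative monoid rings]{$K$-theory of noncommutative monoid rings\\ and the Nilpotence Conjecture}
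\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $K$-theory of $R[M]$, relative to the group ring of the units, in terms of cyclic and topological cyclic homology. Here $R$ is any regular ring and $M$ is any submonoid of a torsion free Farrell--Jones group. Noncommutative forms of the stable Anderson conjecture and of the nilpotence conjecture follow.
\end{abstract}

\maketitle

In \cite{G2,G3} Gubeladze proved his nilpotence conjecture for commutative regular $\QQ$-algebras $R$. It says that if a submonoid $M$ of a torsion free abelian group has no nontrivial units, then each element of $K_i(R[M])$ is carried into $K_i(R)$ by iterating the power maps of $M$. Corti\~nas, Haesemeyer, Walker and Weibel removed the restriction on the characteristic and allowed many noncommutative coefficient rings \cite{C1,C2,C3}. For $K_0$ there is an exact answer, which comes from Gubeladze's solution of Anderson's conjecture: over a field, finitely generated projective modules over the monoid ring are all free precisely when $M$ is seminormal \cite{G1}.

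The problem behind these results is to determine $K_*(R[M])$ from $M$, and to decide when it reduces to $K_*(R)$, as it does for polynomial rings \cite{Q}. This problem does not require $M$ to be commutative. For instance, Gersten solved it for free monoids \cite{Ge}. But the proofs of nilpotence rest on convex geometry or on toric resolution of singularities, and they say nothing about, say, the monoid of positive braids. Here we treat all submonoids of Farrell--Jones groups. These groups, whose definition is recalled below, include all virtually solvable, hyperbolic and finite dimensional CAT(0) groups, mapping class groups, and subgroups of $\GL_n(\QQ)$.

Let $M$ be a submonoid of a group $G$ and $U$ its group of units. The nonunits form an ideal, so there is a splitting of spectra
$$
K(R[M])=K(R[U])\oplus\tK(R[M]).
$$
The $n$-simplices of the cyclic bar construction $\Ncy G$ are the words $(g_0,\ldots,g_n)$ in $G$, with indices read modulo $n+1$. We enlarge $\Ncy M$ to the cyclic set
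$$
\Nsn M=\{(g_0,\ldots,g_n)\in\Ncy G\ :\ g_ig_{i+1}\cdots g_j\in M\ \text{ for }\ j-i\gg0\},
$$
a kind of seminormalization, and put
$$
D(M)=|\Nsn M|\,/\,|\Ncy M|.
$$
The circle group $\TT$ acts on this pointed space, and repetition of words makes its suspension spectrum cyclotomic.

Call the pair $(G,R)$ \emph{admissible} if $G$ is a Farrell--Jones group and one of the following holds:
\begin{itemize}
\item[(i)] $G$ is torsion free and $NK_i(R)=0$ for all $i\in\ZZ$ (e.g., $R$ is regular);
\item[(ii)] $R$ is regular and the orders of the finite subgroups of $G$ are invertible in $R$.
\end{itemize}

By combining the Farrell--Jones assembly map with coefficients \cite{BR}, excision for the fiber of the trace \cite{LT}, and a resolution of posets by semilattices, we prove

\begin{theorem}\label{formula}
Let $(G,R)$ be admissible and $M\subset G$ any submonoid.
\begin{itemize}
\item[(a)] $\tK(R[M])\otimes\QQ\simeq\big(\HH(R\otimes\QQ)\otimes D(M)\big)_{h\TT}$.
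\item[(b)] There is a map
$$
\tK(R[M])\to\Sigma^{-1}\TC\big(\THH(R)\otimes D(M)\big)
$$
which is an equivalence modulo every positive integer.
\end{itemize}
In particular, $\tK(R[M])$ is rational when $\QQ\subset R$, and
$$
K_i(\QQ[M])=K_i(\QQ[U])\oplus\widetilde H_i(D(M)/\TT;\QQ),\qquad i\in\ZZ.
$$
\end{theorem}

This leads to exact criteria. The first is the stable Anderson conjecture for noncommutative monoids. The second shows that, for all $K$-groups together, the coefficient ring $\ZZ$ decides the matter.

\begin{theorem}\label{criteria}
Let $M$ be a submonoid of a torsion free Farrell--Jones group $G$, and let $R$ range over the rings with $NK_*(R)=0$.
\begin{itemize}
\item[(a)] The equality $K_0(R[U])=K_0(R[M])$ holds for all $R$ if and only if it holds for $R=\QQ$, and if and only if $D(M)$ is connected. The last condition means: if $g\in G$ and $g^n\in M$ for all $n\gg0$, then there is $u\in G$ with
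$$
u^{-1}gu\in M\qquad\text{and}\qquad g^nu,\ u^{-1}g^n\in M\ \text{ for }n\gg0.
$$
\item[(b)] The equalities $K_i(R[U])=K_i(R[M])$, $i\in\ZZ$, hold for all $R$ if and only if they hold for $R=\ZZ$, and if and only if $D(M)$ is acyclic.
\end{itemize}
\end{theorem}

To state nilpotence we need a substitute for the power maps. Order $P=G/U$ by divisibility: $xU\le yU$ if $y\in xM$. A tuple in $P$ is \emph{bounded} if it has an upper and a lower bound. An endomorphism $\phi$ of $G$ with $\phi(M)\subset M$ is a \emph{dilation} if, for some $c\ge2$, there is a map $\mu$ from the bounded $c$-tuples in $P$ to $P$ which is monotone, is invariant under cyclic permutations, and satisfies
$$
\mu(gx_1,\ldots,gx_c)=\phi(g)\mu(x_1,\ldots,x_c),\qquad\mu(x,\ldots,x)=\phi(x).
$$
For abelian $G$ the $c$th power map is a dilation, with $\mu=x_1\cdots x_c$. So the next theorem contains the nilpotence conjecture.

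\begin{theorem}\label{nilpotence}
Let $(G,R)$ be admissible, $M\subset G$ a submonoid, and $\phi_1,\phi_2,\ldots$ a sequence of dilations. Then for every $i\in\ZZ$ and $x\in K_i(R[M])$ we have $(\phi_j\cdots\phi_1)_*(x)\in K_i(R[U])$ for $j\gg0$.
\end{theorem}

A monoid is \emph{right LCM} if the intersection of any two principal right ideals is empty or principal. Then every bounded pair in $P$ has a join, and $\mu(x,y)=x\vee y$ makes the \emph{identity} a dilation. This gives

\begin{corollary}\label{lcm}
If $(G,R)$ is admissible and $M\subset G$ is right LCM, then $K_i(R[U])=K_i(R[M])$ for all $i$.
\end{corollary}

Thus, for regular $R$, we have $K_*(R[M])=K_*(R)$ for all Garside monoids, in particular for positive braid monoids. The same holds for free partially commutative monoids and for positive cones of left orders on Farrell--Jones groups. The theorems of Quillen and Gersten are the free commutative and the free case.

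For an example of another kind, let $k$ be the field of real algebraic numbers and $M\subset\GL_n(k)$ the monoid of matrices that shorten no vector. Then $g\mapsto gg^T$ identifies $P$ with the positive definite matrices in their usual order, and the arithmetic mean makes the identity a dilation. Since $\GL_n(k)$ is a directed union of subgroups of the groups $\GL_m(\QQ)$, we get $K_*(R[M])=K_*(R[\mathrm O_n(k)])$ for regular $\QQ$-algebras $R$.

\medskip\noindent\emph{Notice.} Raising generators to powers does not give nilpotence in general. Let $G$ be the product of the Heisenberg group $\langle x,y\rangle$ with an infinite cyclic group $\langle t\rangle$. Let $M$ be generated by $t$, $x^{\pm1}t$, $y^{\pm1}t$, so that $ht^n\in M$ exactly when $h$ has word length at most $n$. Raising these generators to the $c$th power defines an endomorphism $\delta_c$.

Put $w=[x,y]$ and $g=wt$. The length of $w^n$ is $O(\sqrt n)$, so $g^n\in M$ for $n\gg0$. A word of length at most $c$ can represent $w^m$ only if $|m|\le c^2/4$, so the central element $\delta_c(g)=w^{c^2}t^c$ never lies in $M$. Apply Theorem \ref{criteria}(a) to the colimit along any sequence $\delta_{c_1},\delta_{c_2},\ldots$ It shows that some element of $\tK_0(\QQ[M])$ survives the whole sequence.

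\medskip\noindent\emph{Notice.} For commutative monoids the use of traces and cyclic bar constructions is due to \cite{C1,C2,C3}. When such a monoid is seminormal, $\Nsn M$ is essentially the cyclic set $\widetilde\Omega_M$ of \cite{C2}. For plane cusps a formula of the type in Theorem \ref{formula} is the starting point of Hesselholt's paper \cite{He}.

The components of $\Ncy M$ are the classes of the equivalence relation generated by $ab\sim ba$. This is Williams' strong shift equivalence \cite{W}, while $\Nsn M$ records his shift equivalence. So $\tK_1(\QQ[M])\ne0$ whenever the two relations differ on $M$. A different link between these relations and $NK_1$ was found by Boyle and Schmieding \cite{BS}.

We do not know how to remove the Farrell--Jones hypothesis. Already for $M=\Gamma\times\ZZ_+$, with $\Gamma$ a torsion free group, Corollary \ref{lcm} asserts $NK_*(R[\Gamma])=0$.

\medskip\noindent\emph{Conventions}. Rings are associative and unital, and coefficients commute with the monoid. A ring is regular if it is right noetherian and its finitely generated right modules have finite projective dimension. $K$ is nonconnective. Colimits of spaces and spectra are homotopy colimits. We identify a simplicial set with its realization, and a pointed space with its suspension spectrum. Cyclotomic spectra are those of \cite{NS}; their colimits and equivalences are detected on underlying spectra. We use the following known facts.

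\begin{itemize}
\item[(F1)] We call $G$ a \emph{Farrell--Jones group} if, for every additive category $\mathcal A$ with $G$-action, the assembly map
$$
\colim_{G/V}K(\mathcal A*_GG/V)\to K(\mathcal A*_GG/G)
$$
of \cite{BR} is an equivalence. Here $G/V$ runs through the category of $G$-orbits with virtually cyclic (possibly finite) stabilizers. This class is closed under subgroups, finite products and filtered colimits \cite[Theorem 4.3]{L1}. It contains the groups listed above \cite[Theorem 8.12]{L2} and the Garside groups \cite{HO,CC}.

\item[(F2)] Let $E$ be one of the localizing invariants
$$
\fib(K\to\TC),\quad\fib\big(K\otimes\QQ\to\HN(-\otimes\QQ)\big),\quad\HP(-\otimes\QQ).
$$
For an ideal $I$ in a ring $\Lambda$ the relative spectrum $E(I)=E(\Lambda,I)$ depends only on the nonunital ring $I$, and it vanishes when $I$ is nilpotent \cite[\S3]{LT}. The groups $K_i$, $i\le0$, have the same two properties \cite{Ba}.

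\item[(F3)] For a small category $\mathcal C$ there is a natural equivalence of cyclotomic spectra $\THH(R[\mathcal C])\simeq\THH(R)\otimes(\Ncy\mathcal C)_+$, and likewise for $\HH$. See \cite[Theorem 7.1]{HM} and \cite[\S IV.3]{NS}; the case of several objects is the same as that of one.

\item[(F4)] For a prime $p$, the functor $\TC/p$ commutes with colimits of connective cyclotomic spectra, and it lowers connectivity by at most one \cite[Theorem 2.7, Lemma 2.5]{CMM}.
\end{itemize}

\medskip We will prove Theorem \ref{formula} for every \emph{$G$-poset}, that is, a poset $P$ on which $G$ acts by order automorphisms. Maps of $G$-posets are monotone and equivariant. Let $P\q G$ be the category with object set $P$ and
$$
\Hom(y,x)=\{g\in G:x\le gy\}.
$$
Write $\Perf(P)$ for the perfect modules over $R[P\q G]$, and $P^\delta$ for $P$ with the discrete order. For a localizing invariant $E$ let $\tE(P)$ be the cofiber of $E(\Perf(P^\delta))\to E(\Perf(P))$. This map is split by killing the noninvertible morphisms. For $P=G/U$ the category $P\q G$ is equivalent to $M$, so $\tK(P)=\tK(R[M])$.

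If $P$ has finitely many orbits, represented by $x_1,\ldots,x_r$, then
$$
\tE(P)=E(\Lambda_P,I_P).
$$
Here $\Lambda_P\subset\Mat_r(R[G])$ is the ring of matrices whose $(i,j)$ entry is supported on $\{g:x_i\le gx_j\}$, and the ideal $I_P$ is defined by the strict inequalities.

Fix $g\in G$. Write $x\sim_gy$ if $x\le g^ky$ and $y\le g^kx$ for all $k\gg0$. This is an equivalence relation on $\{x:x\sim_gx\}$, and we call its classes \emph{$g$-classes}. A $g$-class $Q$ is $g$-stable and order convex. Each of its finite subsets lies between $g^{-k}x$ and $g^kx$, for $x\in Q$ and $k\gg0$. Hence its nerve $BQ$ is contractible, and $Q$ is also a $g^c$-class for every $c\ge1$. Let
$$
X(g,Q)\subset BQ
$$
consist of the chains $x_0\le\cdots\le x_n$ with $x_n\le gx_0$. Let $X^{\mathrm{sn}}(g,Q)$ be the contractible simplicial set whose set of $n$-simplices is $Q^{n+1}$.

Consider the category with object set $P$ in which every morphism set is $G$. An $n$-simplex of its cyclic nerve is the same as a $G$-orbit of triples $(g,(h_i),(x_i))$ with $h_i\in G$, $x_i\in P$ for $i\in\ZZ$, and
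$$
h_{i+n+1}=gh_i,\qquad x_{i+n+1}=gx_i.
$$
The objects of this simplex are the $h_i^{-1}x_i$, and its arrows are the $h_{i-1}^{-1}h_i$. The cyclic nerve $\Ncy(P)$ of $P\q G$ is given by the condition $x_i\le x_j$ for all $i\le j$. Define $\Nsn(P)$ by the condition $x_i\le x_j$ for $j-i\gg0$. Both conditions are unchanged by shifting the index and by repeating the period. So
$$
D(P)=\Nsn(P)_+/\Ncy(P)_+
$$
is a cyclotomic spectrum, functorially in $P$. As simplicial sets,
\begin{equation}\label{borel}
\begin{aligned}
\Ncy(P)&=EG\times_G\coprod_{(g,Q)}X(g,Q),\\
\Nsn(P)&=EG\times_G\coprod_{(g,Q)}X^{\mathrm{sn}}(g,Q).
\end{aligned}
\end{equation}
Thus the spaces $X(g,Q)$ are the homotopy fibers of $\Ncy(P)\to\Nsn(P)$.

Up to equivalence, none of these invariants changes when an $H$-poset $Q$, for a subgroup $H\subset G$, is replaced by the $G$-poset $G\times_HQ$.

\begin{lemma}\label{one}
The cyclotomic spectra $D(M)$ and $D(G/U)$ are equivalent.
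\end{lemma}

\begin{proof}
The simplices with $x_i=h_iU$ form copies of $\Ncy M$ and $\Nsn M$ in $\Ncy(G/U)$ and $\Nsn(G/U)$. The first inclusion comes from an equivalence of categories. The second is the quotient by $G$ of a map of free simplicial $G$-sets. Its source and target are both disjoint unions of contractible pieces indexed by the pairs $(g,Q)$. So both inclusions are equivalences.
\end{proof}

Call a $G$-poset \emph{elementary} if it has finitely many orbits and maps to a discretely ordered orbit $G/V$ with $V$ virtually cyclic. For a $G$-poset $P$ let $\mathcal I$ be the category of pairs $(G/V,P')$, where $V$ is virtually cyclic and $P'\subset P\times G/V$ is a union of finitely many orbits. A morphism $(G/V,P')\to(G/V',P'')$ is a $G$-map $G/V\to G/V'$ that carries $P'$ into $P''$. All these $P'$ are elementary.

\begin{lemma}\label{assembly}
We have $D(P)\simeq\colim_{\mathcal I}D(P')$. If $G$ is a Farrell--Jones group, then also $\tK(P)\simeq\colim_{\mathcal I}\tK(P')$.
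\end{lemma}

\begin{proof}
Taking images makes $\mathcal I$ cofibered over the orbit category, with directed fibers. Both functors commute with directed unions. So the two colimits are $\colim_{G/V}D(P\times G/V)$ and $\colim_{G/V}\tK(P\times G/V)$.

A $g$-class in $P\times G/V$ is the product of a $g$-class in $P$ with a point of $(G/V)^g$. The functor $G/V\mapsto(G/V)^g$ is corepresented by $G/\langle g\rangle$, so its colimit is contractible. Now \eqref{borel} gives the first claim.

Let $\mathcal A$ be the additive closure of the $R$-linearization of $P\q\{1\}$, with its $G$-action. Then $\mathcal A*_GG/V$ is the additive closure of $R[(P\times G/V)\q G]$. The second claim is (F1), applied to $P$ and to $P^\delta$.
\end{proof}

Let $\phi$ be an endomorphism of $G$. A \emph{mean of arity $c$ over $\phi$} on a $G$-poset $P$ is a monotone, cyclically invariant map $\mu$ from the bounded $c$-tuples to $P$ with $\mu(gx_1,\ldots,gx_c)=\phi(g)\mu(x_1,\ldots,x_c)$. Its \emph{diagonal} is $\bar\mu(x)=\mu(x,\ldots,x)$.

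Means can be composed, by a standard device of universal algebra. If $\nu$ is a mean of arity $d$ over $\phi'$, then
\begin{equation}\label{compose}
(x_0,\ldots,x_{cd-1})\mapsto\nu(y_0,\ldots,y_{d-1}),\quad y_i=\mu(x_i,x_{i+d},\ldots,x_{i+(c-1)d}),
\end{equation}
is a mean of arity $cd$ over $\phi'\phi$ with diagonal $\bar\nu\bar\mu$.

\begin{lemma}\label{mean}
Let $Q$ be a $g$-class in a $G$-poset $P$.
\begin{itemize}
\item[(a)] Let $Z\subset X(g,Q)$ be a finite subcomplex. For $c\gg0$ the space $X(g^c,Q)$ is nonempty and the inclusion $Z\to X(g^c,Q)$ is null-homotopic.
\item[(b)] Let $\mu$ be a mean of arity $c$ over $\phi$, and $Q'$ the $\phi(g)$-class containing $\bar\mu(Q)$. Then $\bar\mu\colon X(g,Q)\to X(\phi(g),Q')$ factors up to homotopy through the inclusion $X(g,Q)\subset X(g^c,Q)$.
\item[(c)] If $P$ is a disjoint union of join-semilattices, then $\Ncy(P)\to\Nsn(P)$ is an equivalence.
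\end{itemize}
\end{lemma}

\begin{proof}
(a) The nerve $BQ$ is contractible, and each of its finite subcomplexes lies in $X(g^c,Q)$ for $c\gg0$.

(b) As in \cite{D}, view a point of $BQ$ as a monotone right continuous step function $\gamma\colon[0,1)\to Q$. The lengths of the steps are the barycentric coordinates. The point lies in $X(g,Q)$ exactly when its extension to $\RR$ by $\gamma(s+1)=g\gamma(s)$ is monotone. We always extend in this way, and similarly for $g^c$.

For $\beta\in X(g^c,Q)$ put $\beta_k(s)=g^{-k}\beta((s+k)/c)$. Then $\beta_{k+c}=\beta_k$ and $\beta_k(s+1)=g\beta_{k+1}(s)$. So the monotone step function
$$
a(\beta)(s)=\mu\big(\beta_0(s),\ldots,\beta_{c-1}(s)\big)
$$
satisfies $a(\beta)(s+1)=\phi(g)a(\beta)(s)$. Its values lie in $Q'$, because $Q'$ is order convex. This defines $a\colon X(g^c,Q)\to X(\phi(g),Q')$.

For $\gamma\in X(g,Q)$ and $1\le\lambda\le c$, the function $\gamma^\lambda(s)=\gamma(\lambda s)$, $s\in[0,1)$, is a point of $X(g^c,Q)$. The map $\gamma\mapsto\gamma^1$ is the inclusion, and $a(\gamma^c)=\bar\mu\circ\gamma$. So $a(\gamma^\lambda)$ is the required homotopy.

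These maps are continuous. Indeed, they send finite subcomplexes into finite subcomplexes, where the topology is given by the metric $\operatorname{length}\{s\in[0,1):\gamma(s)\ne\gamma'(s)\}$.

(c) Joins give means of every arity over the identity, with the identity as diagonal. By (a) and (b) every $X(g,Q)$ is contractible.
\end{proof}

We now describe elementary posets. For a $G$-poset $P$ let $P^\flat$ be the set $P$ with the weaker order
$$
x\le^\flat y\iff x\le y\le gx\ \text{ for some }g\in G.
$$
In this situation also $y\le^\flat gx$. For a poset $Q$ let $\widehat Q$ be its free join-semilattice: the nonempty finite unions of sets $\{y:y\le x\}$, ordered by inclusion. It contains $Q$ as a subposet. Let $P^\sharp$ be the disjoint union of the $\widehat Q$, where $Q$ runs over the connected components of $P^\flat$. We obtain natural maps of $G$-posets
$$
P\longleftarrow P^\flat\longrightarrow P^\sharp.
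$$
The poset $P^\sharp$ will play the part of a resolution of singularities.

Call a nonempty $H$-poset $Q$ \emph{periodic} if it has finitely many orbits and there is an epimorphism $\deg\colon H\to\ZZ$ with finite kernel such that, for all $x,y\in Q$,
$$
x<gy\quad\text{whenever}\quad\deg g\gg0.
$$
Then also $gy<x$ for $\deg g\ll0$. Three consequences are immediate:
\begin{itemize}
\item[(P1)] $x<gx$ implies $\deg g>0$, and $x=gx$ implies $\deg g=0$;
\item[(P2)] each element is incomparable with only finitely many others;
\item[(P3)] for all $a,b\in Q$ the set $\{y:y\le b,\ y\not\le a\}$ is finite.
\end{itemize}

\begin{lemma}\label{periodic}
Let $P$ be elementary, $Q$ a component of $P^\flat$ with more than one element, and $H$ its stabilizer. Then $Q$ and $\widehat Q$ are periodic $H$-posets, for the same degree map.
\end{lemma}

\begin{proof}
All inequalities in this proof refer to $P^\flat$. The group $H$ is virtually cyclic and has finitely many orbits on $Q$. If $x<y$ in $Q$, then $y\le gx$ for some $g\in H$, and so $x<gx$ and $y<gy$. Thus $g$ has infinite order. Choose an infinite cyclic normal subgroup $\langle t\rangle\subset H$ of finite index. Some positive power of $g$ equals $t^b$ with $b\ne0$, and then
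\begin{equation}\label{loop}
x<y\le t^bx<t^by.
\end{equation}

Call $x$ positive if $x<t^bx$ for some $b>0$, and negative if this holds for some $b<0$. No element is both. By \eqref{loop} every element of $Q$ has a sign, and comparable elements have the same sign. As $Q$ is connected, we may assume that all elements are positive. An element of $H$ conjugating $t$ to $t^{-1}$ would change signs, so $t$ is central. The transfer $H\to\langle t\rangle$ then yields an epimorphism $\deg\colon H\to\ZZ$ with finite kernel and $\deg t>0$.

By \eqref{loop} and connectedness, any $x,y\in Q$ satisfy $x\le t^ny$ for all sufficiently divisible $n>0$. Choose $b>0$ with $y<t^by$, and coset representatives $h_1,\ldots,h_l$ of $\langle t^b\rangle$ in $H$. Then $h_iy<t^bh_iy$. So the preceding statement for the pairs $x,h_iy$ gives $x<t^{bk}h_iy$ for all $i$ and all $k\gg0$. Hence $Q$ is periodic.

The required inequalities in $\widehat Q$ follow by looking at generators. An element of $\widehat Q$ is determined by the antichain of its maximal elements. By (P2) there are finitely many orbits of antichains.
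\end{proof}

For a group $H$ with a degree map and $m\ge1$, let $J_m\subset R[H]$ be the nonunital ring spanned by the elements of degree at least $m$.

\begin{lemma}\label{excision}
Let $L$ be a periodic $H$-poset and $x_1\in L$. The orbit representatives $x_1,\ldots,x_r$ can be chosen so that, for $m\gg0$, the ring $\Mat_r(J_m)$ is an ideal of $\Lambda_L$, is contained in $I_L$, and $I_L/\Mat_r(J_m)$ is nilpotent.

Consequently, $\tE(Q)\to\tE(L)$ is an equivalence for every nonempty $H$-stable subposet $Q\subset L$ and every $E$ as in {\rm(F2)}.
\end{lemma}

\begin{proof}
In each orbit choose $x_i\ge x_1$ so that $x_1\le gx_i$ implies $\deg g\ge0$. This is possible by periodicity, and $x_1$ itself qualifies by (P1). If $x_i\le gx_j$, then $x_1\le gx_j$, so $\deg g\ge0$. Thus $\Lambda_L$ is graded in nonnegative degrees. For $m\gg0$ its part of degree at least $m$ is all of $\Mat_r(J_m)$ and lies in $I_L$.

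A nonzero product of $r$ monomials $ge_{ij}\in I_L$ passes through some index twice, so it has positive degree by (P1). Hence $I_L^{rm}\subset\Mat_r(J_m)$.

By Morita invariance and (F2), the corner embedding at $x_1$ gives equivalences
$$
E(J_m)\simeq E(\Mat_r(J_m))\simeq E(I_L)=\tE(L).
$$
Take $x_1\in Q$. The same argument applies to $Q$, compatibly with the inclusion.
\end{proof}

\begin{lemma}\label{lattice}
Let $(G,R)$ be admissible, $H\subset G$ a subgroup, and $L$ a periodic $H$-poset which is a join-semilattice. Then $\tK(L)=0$.
\end{lemma}

\begin{proof}
We use induction on the number of orbits. Choose $a<b$ in $L$ and, by (P3), a minimal element $z$ of $\{y:y\le b,\ y\not\le a\}$. Every $y<z$ satisfies $y\le a$. So the nonempty set $\{y:y<z\}$ is closed under joins. By (P3) each of its elements dominates all but finitely many of the others. It therefore has a greatest element $z_*$.

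Suppose first that $z_*\notin Hz$. Then $L'=L\setminus Hz$ is a periodic subsemilattice with fewer orbits. In $\Perf(L)$ let $C$ be the fiber of the morphism $1\colon z\to z_*$. For $y\in L'$ the conditions $y\le gz$ and $y\le gz_*$ are equivalent, so $\RHom(C,y)=0$. The quotient $\Perf(L)/\Perf(L')$ is generated by $z\cong C$, and the endomorphism ring of $z$ in it is
$$
\RHom(C,z)=R\{g:z\le gz\}\big/R\{g:z\le gz_*\}=R[H_z].
$$
Here $H_z$ is the stabilizer of $z$. So killing the noninvertible morphisms identifies this quotient with $\Perf(L^\delta)/\Perf((L')^\delta)$, up to idempotent completion. Comparing the two localization sequences gives $\tK(L)\simeq\tK(L')$, which vanishes by induction.

Now suppose $z_*=s^{-1}z$ with $s\in H$. Then $\deg s>0$, and $s^{k-1}z$ is the greatest element below $s^kz$. For $y\in L$ there is a least $k$ with $y\le s^kz$, and this forces $y=s^kz$. So $L$ is a chain isomorphic to $\ZZ$, the finite group $F=\ker(\deg)$ acts trivially on it, and $H=F\rtimes\langle s\rangle$. Therefore $\Lambda_L$ is a twisted polynomial ring $R[F]_\alpha[s]$, and $I_L=(s)$.

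In case (i) of admissibility $F$ is trivial and $\tK_*(L)=NK_*(R)=0$. In case (ii) the rings $R[F]$ and $R[F]_\alpha[s]$ are regular. They have no negative $K$-groups, and their other $K$-groups agree by \cite[\S6, Theorem 7]{Q}.
\end{proof}

\medskip\begin{proof}[Proof of Theorem \ref{formula}]
First let $P$ be elementary. Preorder the orbits by the existence of morphisms in $P\q G$. This makes $\Lambda_P$ a block triangular matrix ring with block diagonal part $\Lambda_{P^\flat}$. Hence $\tK(P^\flat)\simeq\tK(P)$. Also, the definitions give
$$
\Ncy(P^\flat)=\Ncy(P),\qquad\Nsn(P^\flat)=\Nsn(P).
$$

By Lemma \ref{periodic}, the map $P^\flat\to P^\sharp$ is a finite disjoint union of maps $G\times_HQ\to G\times_H\widehat Q$. In each of them either $Q=\widehat Q$ is a point, or both posets are periodic. For a localizing invariant $E$ put
$$
\Phi_E(P)=\fib\big(\tE(P^\flat)\to\tE(P^\sharp)\big).
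$$
Lemma \ref{lattice} gives $\Phi_K(P)\simeq\tK(P)$. Lemma \ref{excision} gives $\Phi_E(P)=0$ for the three invariants in (F2). Using the fiber sequence $\Sigma\HC\to\HN\to\HP$, we get
\begin{equation}\label{trace}
\tK(P)\simeq\Phi_{\TC}(P),\qquad\tK(P)\otimes\QQ\simeq\Sigma\,\Phi_{\HC(-\otimes\QQ)}(P).
\end{equation}

To evaluate the right hand sides, let $\widetilde N^{\mathrm{cy}}(P)$ and $\widetilde N^{\mathrm{sn}}(P)$ be the quotients of $\Ncy(P)_+$ and $\Nsn(P)_+$ by $\Ncy(P^\delta)_+$. We claim that both maps
$$
\widetilde N^{\mathrm{cy}}(P^\sharp)\longrightarrow\widetilde N^{\mathrm{sn}}(P^\sharp)\longleftarrow\widetilde N^{\mathrm{sn}}(P^\flat)
$$
are equivalences. For the first this is Lemma \ref{mean}(c). For the second, let $Q$ be any periodic $H$-poset. If $\deg g>0$, then $Q$ is a single $g$-class. If $\deg g<0$, there are no $g$-classes. If $\deg g=0$, the $g$-classes are the fixed points of $g$, and these account for $\Ncy(Q^\delta)$. So \eqref{borel} gives
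$$
\widetilde N^{\mathrm{sn}}(Q)\simeq\big(EH\times_H\{g\in H:\deg g>0\}\big)_+.
$$
This does not depend on $Q$, which proves the claim.

Hence the cofiber of $\widetilde N^{\mathrm{cy}}(P^\flat)\to\widetilde N^{\mathrm{cy}}(P^\sharp)$ is $D(P)$, as a cyclotomic spectrum. By (F3), the equivalences \eqref{trace} become
\begin{equation}\label{elementary}
\begin{aligned}
\tK(P)&\simeq\Sigma^{-1}\TC\big(\THH(R)\otimes D(P)\big),\\
\tK(P)\otimes\QQ&\simeq\big(\HH(R\otimes\QQ)\otimes D(P)\big)_{h\TT}.
\end{aligned}
\end{equation}
Both are zigzags of maps that are natural in the elementary poset $P$.

Now let $P$ be arbitrary, and take the colimit of \eqref{elementary} over the category $\mathcal I$ of Lemma \ref{assembly}. Homotopy orbits commute with colimits, so the second equivalence holds for $P$. The first gives a map
\begin{align*}
\tK(P)&\simeq\colim_{\mathcal I}\Sigma^{-1}\TC\big(\THH(R)\otimes D(P')\big)\\
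&\to\Sigma^{-1}\TC\big(\THH(R)\otimes D(P)\big).
\end{align*}
By (F4) it is an equivalence modulo every prime, hence modulo every positive integer. For $P=G/U$, Lemma \ref{one} gives (a) and (b).

If $\QQ\subset R$, then $\THH(R)$ is rational, and so is $\tK(R[M])$ by (b). The formula for $R=\QQ$ follows because $\TT$ acts on $D(M)$ with finite stabilizers away from the base point.
\end{proof}

\medskip\begin{proof}[Proof of Theorem \ref{criteria}]
Put $P=G/U$ and $D=D(P)\simeq D(M)$.

(a) By \eqref{borel}, $D$ is connected if and only if every $X(g,Q)$ is nonempty, that is, every $g$-class contains an element $y\le gy$. After translating the class so that it contains the coset $U$, this is the stated condition, with $y=uU$. By Theorem \ref{formula} it is equivalent to $\tK_0(\QQ[M])=0$. It remains to deduce from it that $\tK_0(P)=0$ for every $R$.

Let $Q$ be a periodic $H$-poset, with $H\subset G$. Then $H=\langle s\rangle$ with $\deg s=1$, and $J_m=s^mR[s]$. By Lemma \ref{excision} and (F2), the map $K_i(J_m)\to\tK_i(Q)$ is surjective for $i\le0$ and $m\gg0$. Since $NK_*(R)=0$, the boundary map
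$$
\partial_m\colon K_{i+1}\big(R[s]/(s^m),(s)\big)\to K_i(J_m),\qquad i\le0,
$$
is bijective. Its source vanishes for $i<0$. For $i=0$ it is generated by the units $1-as^k$, with $a\in R$ and $k\ge1$.

So all the spectra $\tK(P')$ in Lemma \ref{assembly} are connective, and $\tK_0(P)$ is generated by the images of the groups $\tK_0(P')$. It is therefore generated by the elements
$$
\xi=\iota_x\partial_m(1-as^k).
$$
Here $s\in G$ and $x\in P$ satisfy $x<s^nx$ for all $n\ge m$, and $\iota_x\colon K_0(J_m)\to\tK_0(P)$ comes from viewing $J_m$ as a ring of endomorphisms of $x$. By naturality of the boundary, $\xi$ does not change when $m$ is increased.

The $s$-class of $x$ is also an $s^k$-class, so it contains an element $y\le s^ky$. This inequality is strict, because $y<s^ny$ for $n\gg0$. For $m\gg0$ we have $v<s^nv'$ for all $v,v'\in\{x,y\}$ and $n\ge m$. Then $\iota_x$ and $\iota_y$ are the composites of one map $K_0(\Mat_2(J_m))\to\tK_0(P)$ with the two corner embeddings. So $\iota_x=\iota_y$.

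Now $\iota_y$ factors through $K_0(I)$, where $I\subset sR[s]$ is spanned by the $s^n$ with $y<s^ny$. The ring $I$ contains $J_m$ as an ideal, and $as^k\in I$. Thus $\partial_m(1-as^k)$ is a boundary for the extension $J_m\to I\to I/J_m$, and it vanishes in $K_0(I)$. Hence $\xi=0$.

\medskip (b) If $D$ is acyclic, then by Theorem \ref{formula} the spectrum $\tK(R[M])$ vanishes rationally and modulo every prime. So it vanishes.

Conversely, assume $\tK(\ZZ[M])=0$. Homotopy orbits preserve the lowest nonzero homology group, so $D$ is rationally acyclic by Theorem \ref{formula}(a). It remains to show that the spectrum $Y=D/p$ vanishes for each prime $p$. Suppose not, and let $\pi_kY=\widetilde H_k(D;\FF_p)$ be its lowest nonzero homotopy group.

Repeating words $p$ times gives a Frobenius lift $\psi\colon D\to D^{hC_p}$. We also write $\psi$ for the underlying self-map. In \eqref{borel} it covers $(g,Q)\mapsto(g^p,Q)$. On the fibers it is the map $\gamma\mapsto\gamma^p$ from the proof of Lemma \ref{mean}, which is homotopic to the inclusion $X(g,Q)\subset X(g^p,Q)$. The union of the $X(g^{p^j},Q)$ is the contractible space $BQ$. So $\Ncy(P)$ and $\Nsn(P)$ have the same $\psi$-telescope. Therefore $\psi$ is locally nilpotent on $\pi_*Y$.

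Let $A$ be an $a$-connective cyclotomic spectrum. Let $Z$ be a $k$-connective spectrum with $\TT$-action and a Frobenius lift $\psi$ at $p$ which is locally nilpotent on $\pi_*Z$. We claim that
$$
\Theta(A,Z)=\TC(A\otimes Z/p)\quad\text{is }(a+k+1)\text{-connective}.
$$
(The Tate constructions of $A\otimes Z/p$ at the other primes vanish.) A Frobenius lift is an equivariant map to $Z$ from the pullback of $Z$ along the $p$th power map of $\TT$. So it passes to the Postnikov truncations. By (F4) the claimed bound holds for $\tau_{\ge k+2}Z$. We may thus assume that $Z$ is concentrated in one degree, where it is just an abelian group with an endomorphism. This group is the union of the kernels of the powers of $\psi$. By (F4) and exactness we may assume $\psi=0$. Then the cyclotomic Frobenius of $A\otimes Z/p$ is null, and $\Theta(A,Z)$ is the fiber of the canonical map from $\TT$-homotopy fixed points to the Tate construction. This fiber is $\Sigma(A\otimes Z/p)_{h\TT}$, which proves the claim.

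For a $p$-complete bounded below spectrum $Z$ with Frobenius lift, \cite[Proposition IV.3.4]{NS} identifies $\TC(Z)$, up to $p$-completion, with the pullback of the transfer $\Sigma Z_{h\TT}\to Z$ along $1-\psi$. On $Y/p$ the map $1-\psi$ is an equivalence. So for the sphere spectrum $\mathbb S$ we get
$$
\pi_{k+1}\Theta(\mathbb S,Y)=\pi_{k+1}\Sigma(Y/p)_{h\TT}=\pi_kY\ne0.
$$
The cofiber of $\mathbb S\to\THH(\ZZ)$ is $2$-connective. By the claim, $\pi_{k+1}\Theta(\THH(\ZZ),Y)$ is the same nonzero group. But $\Theta(\THH(\ZZ),Y)=0$ by Theorem \ref{formula}(b), a contradiction.
\end{proof}

\medskip\begin{proof}[Proof of Theorem \ref{nilpotence}]
Let $G_\infty$, $M_\infty$, $U_\infty$ and $P_\infty$ be the colimits of $G$, $M$, $U$ and $P=G/U$ along $\phi_1,\phi_2,\ldots$ Then $U_\infty$ is the group of units of $M_\infty\subset G_\infty$, and $P_\infty=G_\infty/U_\infty$. The pair $(G_\infty,R)$ is admissible, by (F1) and because elements of prime order lift to a finite stage. Since $K$ commutes with filtered colimits, we must show that $\tK(R[M_\infty])=0$. By Theorem \ref{formula} and \eqref{borel} it suffices to show that $X(g,Q)$ is contractible for every $g\in G_\infty$ and every $g$-class $Q\subset P_\infty$.

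Let $Z\subset X(g,Q)$ be a finite subcomplex, possibly empty. Choose a finite nonempty set $S\subset Q$ containing its vertices. For some $n\ge1$ we have
$$
x\le g^ny\quad\text{and}\quad x\le g^{n+1}y\qquad\text{for all }x,y\in S.
$$
These finitely many inequalities force $S$ to lie in one $g$-class, since every large integer is a sum of copies of $n$ and $n+1$. They, and the inequalities defining the simplices of $Z$, already hold at some finite stage $l$. So $Z$ lifts to $X(g_l,Q_l)$, where $g_l\in G$ lifts $g$ and $Q_l\subset P$ is a $g_l$-class mapping into $Q$.

By \eqref{compose}, the map $\phi_j\cdots\phi_{l+1}$ is the diagonal of a mean of arity $c\ge2^{j-l}$. By Lemma \ref{mean}(b), the map $X(g_l,Q_l)\to X(g,Q)$ factors up to homotopy through $X(g_l^c,Q_l)$. Taking $j\gg0$, Lemma \ref{mean}(a) shows that $X(g,Q)$ is nonempty and that $Z$ is null-homotopic in it. As $Z$ was arbitrary, $X(g,Q)$ is contractible.
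\end{proof}

\end{document}
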